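\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\KG}{KG}
\def\K{\mathcal K}\def\F{\mathcal F}\def\N{\mathcal N}\def\V{\mathcal V}
\def\W{\mathcal W}\def\Sm{\mathcal S}\def\Oo{\mathcal O}\def\G{\mathcal G}
\def\Hh{\mathsf H}\def\rr{\mathfrak r}\def\wM{\widehat M}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\smallskip\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{\bf Domesticity and the Krull--Gabriel Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $A$ be a finite-dimensional algebra over an algebraically closed field. If $A$ is domestic, finitely many families of homogeneous tubes contain almost all indecomposables of each dimension. Does this control the remaining modules and the maps between them? We show that it does: every domestic algebra has finite Krull--Gabriel dimension. This is the implication from domesticity in Prest's conjecture. In particular, domestic algebras have no superdecomposable pure-injective modules.

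Each family attaches a matrix pencil to a module. By reductions of subspace problems we show that only finitely many exceptional indecomposables have no long Kronecker block. By cutting modules along long blocks and gluing them again, we bound the number of long blocks in an indecomposable.
\end{abstract}

\section{Introduction}

\subsection{Domestic algebras}

Let $A$ be a finite-dimensional algebra over an algebraically closed field $k$. A \emph{family} is an $A$-$R$-bimodule $M$ which is free of finite rank over a ring $R=k[x,f^{-1}]$. Put $M_\mu[n]=M\otimes_RR/(x-\mu)^n$ and $M_\mu=M_\mu[1]$. To \emph{shrink} a family is to invert a further polynomial.

\st{Definition 1.1.1} A finite list of families is \emph{complete} if, in each dimension, all but finitely many indecomposables have the form $M_\mu[n]$ with $M$ in the list. The algebra $A$ is \emph{domestic} if it has a complete list.

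\st{Theorem 1.1.2} (Crawley-Boevey \cite{CB1}, \cite[\S5]{CB2}) \emph{A domestic algebra has a complete list $M^1,\dots,M^s$ such that the $A$-modules $G_i=M^i\otimes k(x)$ are indecomposable and pairwise non-isomorphic, and each functor $M^i\otimes-$ preserves indecomposability, isomorphism classes and almost split sequences.}

\medskip
Thus the modules $M^i_\mu[n]$, $n\ge1$, form a homogeneous tube. Zhang and Xu \cite{ZX} proved that homogeneity of almost all modules characterizes tameness; see \cite{CCWX} for a shorter proof. These results do not describe the modules outside the homogeneous tubes. There are usually infinitely many of them, and the maps between different tubes pass through them.

\subsection{The Krull--Gabriel dimension}

Let $\F(A)$ be the abelian category of finitely presented functors from $A$-mod to vector spaces. Put $\F_{-1}=0$, and let $\F_n$ consist of the functors of finite length modulo $\F_{n-1}$. The \emph{Krull--Gabriel dimension} $\KG(A)$ is finite if $\F_n=\F(A)$ for some $n$, and is then the least such $n$.

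Prest conjectured that $A$ is domestic if and only if $\KG(A)$ is finite; see \cite[9.1.15]{P} and \cite{Pa2}. Finiteness has been proved for tame hereditary algebras \cite{G}, and for the domestic algebras in several classes: string algebras \cite{LPP}, strongly simply connected algebras \cite{W}, cycle-finite algebras \cite{Sk}, standard self-injective algebras \cite{Pa1} and skew-gentle algebras \cite{Sa}. In these classes the indecomposables are known. For general domestic algebras they are not, and Skowro\'nski suggested candidates for a counterexample \cite[Remark 7.6]{Pa2}.

\subsection{The main theorem: domesticity and finite dimension}

\st{Main theorem 1.3.1} \emph{Every domestic finite-dimensional algebra over an algebraically closed field has finite Krull--Gabriel dimension.}

\medskip
The following are standard consequences of finite Krull--Gabriel dimension \cite{P,K}. The first was also conjectured by Prest.

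\st{Corollary 1.3.2} \emph{A domestic algebra has no non-zero superdecomposable pure-injective module. Its Ziegler spectrum has finite Cantor--Bendixson rank, and $\rad^{\omega n}(A\text{-mod})=0$ for some integer $n$.}

\medskip
The opposite implication of Prest's conjecture is not treated here.

\subsection{The outline of the proof}

A presentation of $M^i$ attaches a matrix pencil to every module (Section 2). For a string module, the long blocks of this pencil are the long stretches along which the string winds around the $i$-th band. Counting such stretches gives the Krull--Gabriel dimension of a domestic string algebra \cite{S,LPP}. We use the same count, without a classification of modules.

Section 3 shows that finitely many exceptional indecomposables have no long block. The reduction used there is a form of the differentiation of Nazarova and Roiter \cite{NR}; compare \cite{GNRSV}. Schlegel \cite{Sc} obtained related results assuming that the Krull--Gabriel dimension is defined.

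Sections 5 and 6 bound the number of long blocks in an indecomposable. We cut a module along its long blocks. The endomorphisms of the ends form an order, and domesticity leaves only finitely many ways of gluing the ends again. Section 4 shows that such an order is nodal, as in the work of Drozd and Greuel on orders and curves \cite{D,DG}. This gives the bound when a large gap separates long blocks from short ones. The delicate step is to create a gap without decomposing the module. Section 7 constructs the Krull--Gabriel filtration.

Apart from standard facts, we use Theorem 1.1.2, the theorem of Nazarova and Roiter (3.1.1), and the description of vector bundles on domestic weighted projective lines (4.3).

\subsection{Notations}

We assume that $A$ is basic and domestic, and fix a list as in 1.1.2. Modules are finite-dimensional left modules, except for families and the modules built from them in Section 6. Maps are composed from right to left. We write $D$ for $k$-duality and $\nu$ for the Nakayama functor. Functors are extended to all modules by direct limits.

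\section{Pencils}

\subsection{Small functors}

Every $F\in\F(A)$ has a resolution
\begin{equation}\label{res}
0\to\Hom(T_2,-)\to\Hom(T_1,-)\to\Hom(T_0,-)\to F\to0 .
\end{equation}
So $F$ is exact on any short exact sequence on which the three functors $\Hom(T_j,-)$ are exact. For a family $M$ with $R$-dual $M^*$ we have $\Hom_A(T,M\otimes U)=\Hom_R(M^*\otimes_AT,U)$. Hence there is an integer $d_M(F)$ such that
$$\dim F(M_\mu[n])-n\,d_M(F)$$
is eventually constant in $n$ for every $\mu$, and is zero for all $n$ for almost all $\mu$. We call $F$ \emph{small} if $d_{M^i}(F)=0$ for all $i$. The small functors form a Serre subcategory $\Sm$.

The multiplicity of an indecomposable summand is the dimension of a finitely presented simple functor. This gives the following fact, for any algebra.

\st{Lemma 2.1.1} \emph{Let $Y$ be a module and $M$ a family. After shrinking, either $M\cong Y'\otimes_kR$ with $Y'\in\operatorname{add}Y$, or no $M_\mu[n]$ belongs to $\operatorname{add}Y$.}\eop

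\subsection{Blocks}

A pencil $b_0+xb_1:V_0\to V_1$ defines a map $V_0\otimes\Oo(-1)\to V_1\otimes\Oo$ on $\mathbb P^1$. Indecomposable pencils are called \emph{blocks}. A block has \emph{type $+$} and \emph{length} $n$ if its cokernel is $\Oo(n)$. The duals of these have \emph{type $-$}. The others are \emph{Jordan blocks}, with cokernel of some length $n$ supported at a point $\lambda$. We regard an $R$-module $U$ as the pencil $x-x_U$.

Let $M=M^i$. Take a minimal projective presentation of $M\otimes k(x)$, clear denominators, and linearize it by adding an identity map. After shrinking we obtain a presentation
$$p=p_0+xp_1:P_1\otimes R\to P_0\otimes R$$
of $M$. Put $p^*=\Hom_A(p,A)$. The families $\Cok p^*$ and $M^*$ have isomorphic fibres at almost all $\mu$, because $D\mathrm{Tr}\,M_\mu\cong M_\mu$. Homomorphisms commute with specialization at almost all $\mu$, so after shrinking $\Cok p^*\cong M^*$.

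Let $\kappa(X)=\kappa_i(X)$ be the pencil $\Hom_A(p,X)$, and $C(X)$ its cokernel sheaf. Over $R$ we have $C(X)=M^*\otimes_AX$. The exact functor $\kappa_i$ has a left adjoint $\Psi_i$, and
\begin{equation}\label{adj}
\Hom_A(M\otimes U,X)=\Hom(U,\kappa X),\qquad \Hom_A(X,M\otimes U)=\Hom(\kappa X,U)=\Hom_R(C(X),U).
\end{equation}
The \emph{blocks of $X$} are the blocks of the pencils $\kappa_1(X),\dots,\kappa_s(X)$. Passing to $A^{op}$, $p^*$ and $DX$ interchanges the types $+$ and $-$.

The points of $\operatorname{Spec}R$ and their tubes are called \emph{good}. The other points of $\mathbb P^1$ are \emph{bad}. We shrink so that each family has at least two bad points and different families have no common good tube. A module is \emph{exceptional} if it has no summand in a good tube. There are finitely many exceptional modules of each dimension.

\st{Lemma 2.2.1} \emph{If $X$ has no summand in the good tube at $\mu$, then $C(X)$ has no torsion at $\mu$. After shrinking, there are pencils $S_{ij}$ such that}
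\begin{equation}\label{split}
\kappa_i(M^i)\cong R\oplus(S_{ii}\otimes_kR),\qquad \kappa_j(M^i)\cong S_{ij}\otimes_kR\quad(j\ne i).
\end{equation}
\emph{The inclusion and projection of the summand $R$ correspond under \eqref{adj} to the identity of $M^i$, up to a unit of $R$.}

\pf A map to $M_\mu[n]$ which is not a split epimorphism factors through $M_\mu[n+1]\oplus M_\mu[n-1]$, and $M_\mu[n-1]\to M_\mu[n]\to M_\mu$ is zero. So a map $X\to M_\mu$ lifts to every $M_\mu[n]$ if $X$ has no summand in the tube. By \eqref{adj} this is the first assertion. In the same way the radical endomorphisms of $M_\mu$ lift to every $M_\mu[n]$, while the identity neither lifts nor extends to $M_\mu[2]$. Hence $\kappa_i(M^i_\mu)$ has exactly one Jordan block at a good point. It has length one and is split off by the two maps corresponding to the identity. Their composite is therefore a unit of $R$. The fibres of the complement, and those of $\kappa_j(M^i)$ for $j\neq i$, have blocks from a finite set. Apply Lemma 2.1.1. \eop

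Fix $m_0$ greater than the lengths of all blocks of the $S_{ij}$, and call a block \emph{long} if its length is at least $m_0$. Put $T_*=A\oplus\bigoplus\Psi_j(S_{ij})$. We shrink once more, for $A$ and for $A^{op}$, so that $T_*$ is exceptional. The families are now fixed.

\section{Modules without long blocks}

In this section we prove that only finitely many exceptional indecomposables have blocks of bounded length.

\subsection{Subspace problems}

A \emph{subspace problem} consists of a Hom-finite Krull--Schmidt category $\K$ and a functor $F:\K\to k$-mod. An \emph{$F$-space} is a pair $(X,U)$ with $X\in\K$ and $U\subseteq F(X)$. The problem is \emph{finite} if $\K$ has finitely many indecomposables. In that case $F$-spaces are modules over a finite-dimensional algebra, so complete lists make sense. A family is an object $X$ with a direct summand of $F(X)\otimes R$. Its \emph{size} is $\dim F(X)$.

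\st{Theorem 3.1.1} (Nazarova--Roiter \cite{NR}; see also \cite{R}) \emph{A finite subspace problem with finitely many indecomposable $F$-spaces in each dimension has finitely many in all.}

\medskip
The next lemma goes back to the same source.

\st{Lemma 3.1.2} \emph{Let $\K$ be a full subcategory of a module category, and suppose that each restriction of $F$ to finitely many indecomposables has a complete list.}

(1) \emph{If $X$ is indecomposable, then $\dim F(X)\le4$. Either $F(X)$ is uniserial over $\End(X)$, or it is a plane on which $\End(X)$ acts by scalars.}

(2) \emph{In each dimension $F$ vanishes on almost all indecomposables.}

\pf A complete list bounds the number of parameters linearly in the dimension.

(1) Let $e_1,e_2,\dots$ be the dimensions of the radical layers of $F(X)$. A subspace of $F(X^{2a})$ induces arbitrary subspaces in the layers, and automorphisms act on these through $GL_{2a}$. This gives at least $(\sum e_j^2-4)a^2$ parameters. So $\sum e_j^2\le4$.

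(2) On the indecomposables of one dimension, $F$ has finite Loewy length by the Harada--Sai lemma. If its support there is infinite, some layer has five non-isomorphic simple summands. Subspaces of $V_1\oplus\dots\oplus V_5$ modulo $\prod GL(V_j)$ have quadratically many parameters. \eop

In the second case of (1) we call $X$ a \emph{Kronecker object}.

\subsection{Reductions}

Let $V$ be a quotient of $F$. Suppose that $Y_0$ is indecomposable, that $F(Y_0)=V(Y_0)=ky$, and that every linear form on every $V(X)$ is induced by a map $X\to Y_0$. Let $\langle y\rangle$ be the subfunctor generated by $y$, and put $F'=F/\langle y\rangle$. Call $(X,U)$ \emph{faithful} if $U\to V(X)$ is injective.

\st{Lemma 3.2.1} \emph{Projection to $F'$ induces an additive bijection from the isomorphism classes of faithful $F$-spaces without summands $(Y_0,0)$, $(Y_0,ky)$ to those of $F'$-spaces without summands $(Y_0,0)$.}

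\pf Regard $F'$-spaces modulo maps factoring through $\operatorname{add}Y_0$. Given $(X,U')$, lift $U'$ to $F(X)$ and take the graph in $F(X\oplus Y_0\otimes U')$. This is faithful, so the projection is dense. If $(X,U)$ is faithful, every linear map $U\to\langle y\rangle(X')$ is induced by a map $X\to X'$ through $\operatorname{add}Y_0$. So morphisms can be corrected to preserve the lifted subspaces, and the projection is full. Finally, a non-nilpotent endomorphism factoring through $\operatorname{add}Y_0$ splits off one of the two excluded spaces. \eop

We use two instances.

(a) Let $ka\subseteq\rad A$ be a one-dimensional ideal, with $a=e'ae$ for primitive idempotents $e,e'$. Let $S,S'$ be the corresponding simple modules. Put $\K=(A/ka)$-mod and $F=\Ext_A^1(S,-)$. Multiplication by $a$ maps $F(X)$ to $e'\operatorname{soc}X$; let $V(X)$ be the image. Let $Y_0$ be the injective hull of $S'$ in $\K$. An $A$-module is an extension of a power of $S$ by the kernel of $a$. In this way $A$-modules correspond to faithful $F$-spaces.

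(b) Let $(\K_0,F_0)$ be a finite problem, and $F_1$ a maximal subfunctor of $F_0$, with simple quotient supported at $X_1$. Let $\K$ be the category of $F_1$-spaces, and put
$$F(X,U_1)=F_0(X)/U_1,\qquad V=F_0/F_1,\qquad Y_0=(X_1,F_1(X_1)).$$
Taking $U_1=U\cap F_1(X)$ identifies $F_0$-spaces with faithful $F$-spaces.

\st{Lemma 3.2.2} \emph{In both instances a complete list of the original problem gives one for each finite restriction of $F'$, every family being either omitted or replaced by one family. In {\rm(b)} sizes do not increase. If a family with non-zero subspace is retained with the same size, then $X_1$ is a Kronecker object and occurs in that family.}

\pf After shrinking, a family determines a family of objects of $\K$, compatibly with tensor products. By Lemma 2.1.1 we may assume that either none of its members lies in the finite restriction, with $Y_0$ adjoined, or it is constant and lies there. In the first case omit the family. In the second it projects to a family of $F'$-spaces.

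Equality of sizes in (b) means that $U_1=0$ and $\langle y\rangle(X,0)=0$. Then $U$ embeds in $V$, so $X_1$ occurs in $X$. If $F_0(X_1)$ were uniserial, some endomorphism of $X_1$ would kill its radical $F_1(X_1)$ without killing $F_0(X_1)$. This would give $\langle y\rangle(X_1,0)\ne0$. Now use 3.1.2(1). \eop

\subsection{The finiteness theorem}

A \emph{gauge} is an additive function $\varphi\ge0$ on isomorphism classes which is at least $1$ on almost all indecomposables of each dimension, and which changes by a bounded amount under an elementary step. For modules, an elementary step is the passage to a maximal submodule. For $F$-spaces it is the passage to a hyperplane of $U$. A gauge is \emph{proper} if every set of indecomposables on which it is bounded has bounded dimension.

\st{Proposition 3.3.1} \emph{Every gauge on a domestic algebra, or on a finite subspace problem with a complete list, is proper.}

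\pf In (a) or (b), transport $\varphi$ to $F'$-spaces by Lemma 3.2.1. An elementary step there corresponds to an elementary step followed by the removal of at most one summand $(Y_0,0)$. So we obtain a gauge. We claim:
\begin{quote}
$(*)$ if $\varphi$ is not proper, but is proper on $\K$, then it is not proper on some finite restriction of $F'$.
\end{quote}
Indeed, let $Y$ be an indecomposable summand of $X$. By 3.1.2(1), at most four elementary steps split $(Y,0)$ off an $F'$-space $(X,U)$. So a bound on $\varphi(X,U)$ bounds $\varphi(Y,0)$, and hence the dimension of $Y$. By 3.1.2(2), only finitely many such $Y$ have $F'(Y)\ne0$. This proves $(*)$.

By (a), $(*)$ and induction on $\dim A$, it is enough to treat finite subspace problems. Choose a counterexample $(\K_0,F_0)$ and a complete list for which the triple
$$(\text{number of families},\ \text{least size of a family},\ \text{length of }F_0)$$
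is lexicographically least. The list is non-empty by Theorem 3.1.1, and none of its families is constant.

Let $F_1$ be any maximal subfunctor. By minimality $\varphi$ is proper on $F_1$-spaces. So $(*)$ gives another counterexample. By minimality every family is retained, and those of least size keep their size. By 3.2.2, $X_1$ is a Kronecker object. The lines in $F_0(X_1)$ are pairwise non-isomorphic, so the list contains a family supported at $X_1$ of the least possible size $2$. Applying 3.2.2 to this family and any other maximal subfunctor, we see that the whole top of $F_0$ is supported at $X_1$.

The duality $(X,U)\mapsto(X,U^\perp)$ gives an equally minimal counterexample $(\K_0^{op},DF_0)$. So the socle of $F_0$ is supported at $X_1$ too. But $F_0$ is generated by $F_0(X_1)$, so $(\rad F_0)(X_1)=0$. Thus $\rad F_0=0$, and the problem is the Kronecker problem. An indecomposable supported on $X_1^n$ is connected by at most three elementary steps and their inverses to a sum of $n$ general lines. Its gauge is at least $n$ minus a constant, a contradiction. \eop

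\st{Theorem 3.3.2} \emph{For each $m$, only finitely many exceptional indecomposables have all their blocks of length at most $m$.}

\pf These modules have blocks from a finite set $\mathcal B$. Let $\varphi(X)$ be the total dimension of the blocks of $X$ outside $\mathcal B$. It is a linear combination of functions $\dim\Hom(T,X)$ and is positive on good tubes. So it is a gauge, and 3.3.1 applies. \eop

\section{Orders with finitely many gluings}

This section contains the linear algebra needed in Sections 5 and 6.

\subsection{Flags}

Let $E_\alpha$, $\alpha\in\Delta$, be finitely many free $k[[t]]$-modules of the same finite rank. An \emph{order} is a $k$-subalgebra $\Gamma\subseteq\prod\End(E_\alpha)$ containing $t^c\prod\End(E_\alpha)$ for some $c$. An \emph{object} $Y$ is an idempotent matrix over $\Gamma$. Its images are lattices $Y_\alpha$, and its \emph{total rank} is the sum of their ranks.

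A \emph{chain} at $\alpha$ is a sequence $\dots\supset L_j\supset L_{j+1}\supset\cdots$ of $\Gamma$-stable lattices in $E_\alpha[t^{-1}]$, stable under multiplication by $t^{\pm1}$, whose \emph{steps} $L_j/L_{j+1}$ are semisimple over $\Gamma$. Given a chain at each $\alpha$, let $\rr$ consist of the tuples of maps taking every $L_j$ into $L_{j+1}$. Then $\rad\Gamma=\Gamma\cap\rr$. The simple summands of the steps in one period are called \emph{slots}. Each slot belongs to an indecomposable object, and the number of slots of that object is its total rank.

\st{Lemma 4.1.1} \emph{Suppose that each $GL_n(\Gamma)$ has finitely many orbits on tuples of complete flags in the spaces $E_\alpha^n[t^{-1}]$. Then the chains can be chosen so that $\rad\Gamma=\rr$. Indecomposable objects have total rank at most $2$. Each step has one slot, or two slots belonging to different objects of total rank $1$.}

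\pf By the Krull--Schmidt theorem the hypothesis holds for every object. For any chains put $Q=\rr/(\rad\Gamma+\rr^2)$. Regard a basis of this bimodule as a set of arrows between indecomposable objects. We claim that for each indecomposable $Y$
\begin{equation}\label{valence}
\#\{\text{slots of }Y\}+\#\{\text{arrows starting at }Y\}+\#\{\text{arrows ending at }Y\}\le2 .
\end{equation}
Otherwise choose three such items, including a slot. Form the sum of $Y^3$ and, for each chosen arrow, a further summand $Y'^3$, where $Y'$ is its other end. Order the summands so that the chosen arrows go from earlier to later ones. In each summand choose flags which induce prescribed flags in the three-dimensional multiplicity spaces of its slots. Concatenate these flags and apply $1+z$, where $z\in\rr$ lifts the sum of the chosen arrows tensored with the identity matrix.

An isomorphism $g$ between two such tuples satisfies $g(1+z)=(1+z)b$, where $b$ preserves the chains and has no component from an earlier to a later summand. Modulo $\rr$, this says that $g$ is triangular and that its diagonal blocks, which lie in $GL_3(k)$, respect the prescribed flags. In $Q$, it says that diagonal blocks joined by a chosen arrow are equal. So three arbitrary flags in $k^3$, up to $GL_3(k)$, are an invariant. There are infinitely many such triples. This proves \eqref{valence}.

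If we subdivide a step, adjacent slots of that step are joined by an arrow. So \eqref{valence} gives the last two assertions. Now take chains with as few steps as possible, and suppose that there is an arrow $Y\to Y'$. By \eqref{valence}, $Y$ and $Y'$ are different and have one slot each. These slots are alone in their steps. Otherwise we could subdivide, keeping the two slots adjacent, and obtain a second arrow at $Y$ or $Y'$. The arrow shows that $\rad\Gamma$ acts as zero from the first step to the second. Thus the two steps can be merged, a contradiction. Hence $\rr=\rad\Gamma+\rr^2$. A power of $\rr$ lies in $\Gamma$, so $\rr=\rad\Gamma$. \eop

We always use these chains. Then $t\End(L_j)\subseteq\Gamma$, and every $\Gamma$-stable lattice lies between two consecutive $L_j$. Two objects sharing a step are called \emph{twins}. Two different objects of total rank one at $\alpha$ are twins exactly when all composites $Y\to Y'\to Y$ are divisible by $t^2$.

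\st{Remark 4.1.2} Suppose that the orders $\Gamma(Y)$ are the endomorphism rings of the objects of an additive category, and that all satisfy 4.1.1. There is an object $P$ such that, for every $Y$ and $\alpha$, some step $L_j/L_{j+1}$ of $\Gamma(Y\oplus P)$ contains only slots of $P$. Indeed, take one slot at each $\alpha$, and add an object containing its twin if there is one anywhere in the category. Since $\rr L_j=L_{j+1}$, the lattice $L_j$ is generated over $\Gamma(Y\oplus P)$ by its $P$-part. So is the dual lattice $L_{j+1}^*$.

\medskip
Suppose that $\Gamma=\prod\Gamma_\alpha$. Call $\alpha$ \emph{active} if it carries twins or an indecomposable of rank two. At an active point there is an object of rank two whose endomorphisms act on $L_j/tL_j$ through an algebra of dimension at most two. At any other point, $\Gamma_\alpha$ is the full stabilizer of its chain. An endomorphism \emph{separates} if its characteristic polynomial has two distinct roots modulo $t$.

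\st{Lemma 4.1.3} \emph{If $\Gamma=\prod\Gamma_\alpha$ and $E_\alpha$ has rank greater than two, then any flag in $L_j/tL_j$ is preserved by a separating element of $\Gamma_\alpha$.}

\pf Two flags have a common adapted basis. So any endomorphisms of the steps which preserve the induced flags lift to a map preserving both the flag and the chain. As $\rr\subseteq\Gamma$, we may work on the steps. There the problem is a sum of problems of three kinds: one flag in a space, two flags in a space, and one flag in $V\oplus V'$ under $GL(V)\times GL(V')$. These have Dynkin type $A$, $A$ and $D$. Each of their indecomposables contributes at most two to the rank. \eop

\subsection{Gluing two lattices}

Let $\Delta$ have two elements, with lattices $T$ and $B$. A \emph{gluing} of an object $Y$ is an isomorphism $\phi:Y_B[t^{-1}]\to Y_T[t^{-1}]$. Morphisms are pairs $(\gamma,\beta)$ over $\Gamma$ with $\gamma\phi=\phi'\beta$. A set of gluings is \emph{bounded} if $\phi$ and $\phi^{-1}$ have poles of bounded order. We call $\Gamma$ \emph{discrete} if, for each $n$, every bounded set of gluings of the free object of rank $n$ has finitely many isomorphism classes. By Krull--Schmidt the same then holds for all objects.

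\st{Proposition 4.2.1} \emph{A discrete order satisfies 4.1.1 and is a product $\Gamma_T\times\Gamma_B$. Every gluing of rank greater than two has a separating endomorphism.}

\pf A gluing with elementary divisors $1,t^c,t^{2c},\dots$ determines arbitrary flags modulo $t^c$ on both sides. So 4.1.1 applies. An indecomposable with one slot on each side would have infinitely many gluings, parametrized by $k^\times$. Hence $\Gamma$ is a product. If both sides were active, two groups of dimension at most two, with a common scalar acting trivially, would have finitely many orbits on $GL_2(k)$. So we may assume that $\Gamma_B$ is the stabilizer of a chain. A lattice and a chain have a common adapted basis. Thus, for $L$ in the chain of $T$, the ring $\End(L)\cap\phi\Gamma_B\phi^{-1}$ maps onto the stabilizer of a flag in $L/tL$. Apply 4.1.3. \eop

\subsection{Gluing on the projective line}

Now let $\Delta\subset\mathbb P^1$, with $t$ a local parameter at each point. A \emph{gluing} of $Y$ is a vector bundle together with identifications of its completions at $\Delta$ with the $Y_\alpha$. Morphisms are maps of bundles whose completions are morphisms over $\Gamma$. A set of gluings is \emph{bounded} if it involves finitely many isomorphism classes of bundles. Discrete orders are defined as in 4.2.

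A bundle with flags of $p_\alpha$ steps in the fibres at $\Delta$ is a bundle on a weighted projective line \cite{L}. If $\sum(1-1/p_\alpha)<2$, the indecomposable ones have rank at most $6$, and there are finitely many up to twists by $\Oo(1)$. If at most two weights exceed $1$, they are line bundles \cite{GL}.

\st{Proposition 4.3.1} \emph{Let $\Gamma$ be discrete and have an object of rank one at every point. Then $\Gamma$ satisfies 4.1.1 and is a product $\prod\Gamma_\alpha$. Let $p_\alpha=\infty$ if $\alpha$ is active, and let $p_\alpha$ be the number of steps in a period otherwise. Then}
\begin{equation}\label{weights}
\sum_\alpha(1-1/p_\alpha)<2 ,
\end{equation}
\emph{and every gluing of rank greater than six has a separating endomorphism.}

\pf The bundle $\Oo(1)\oplus\Oo(2)\oplus\cdots$ has a canonical complete flag, so 4.1.1 applies. An object of rank one at every point has infinitely many gluings of the same degree if one of its indecomposable summands meets two points. So the given object splits into summands at single points. We can add these to any indecomposable meeting two points, and get the same contradiction. Hence $\Gamma$ is a product.

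Choose an object of rank $r$ at every point, with steps of equal dimension at the inactive points, and with $r/2$ copies of the rank two object at each active point. Use lattices from the chains, and glue them to a trivial bundle. At $\alpha$, the endomorphisms of the object have codimension at least $(1-1/p_\alpha)r^2/2$ modulo $t$. The group $PGL_r$ has dimension $r^2-1$. This gives \eqref{weights}.

Given a gluing, replace its lattices by members of the chains. If no point is active, it is a bundle on a weighted line, and the assertion follows. If $\alpha$ is active, at most one other point has weight greater than one. The bundle with its flag at that point is a sum of line bundles. These are totally ordered by maps which do not vanish at $\alpha$. So its endomorphisms induce the full stabilizer of a flag in the fibre at $\alpha$. Apply 4.1.3. \eop

\section{Long blocks of types $+$ and $-$}

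Fix $M=M^i$. We treat type $+$; all statements have duals for type $-$. Let $E(X)$ be $C(X)$ modulo torsion, and let $E_m(X)$ be the subbundle formed by its summands $\Oo(n)$ with $n\ge m$. Both are functors of $X$. The letter $U$ denotes an $R$-module of finite length.

\subsection{Modifications}

The presentation $p\otimes U$ gives a natural embedding
$$\Ext^1_A(M\otimes U,X)\subseteq C(X)\otimes_RDU=\Ext^1_R(U,C(X))=\Ext^1(U,\kappa X).$$
It is obtained by applying $\kappa$ and pulling back to the summand $U$ in \eqref{split}.

\st{Lemma 5.1.1} \emph{For each finite-dimensional submodule $T\subset M$ there is an $n$ with the following property. If $X$ is exceptional, every class in $\Ext^1_R(U,E_n(X))$ belongs to $\Ext^1_A(M\otimes U,X)$, and vanishes when pulled back along any map $T\to M\otimes U$, $z\mapsto z\otimes u$.}

\pf Continue $p$ by one step to a resolution of $M$ over $R$, with next term $P_2\otimes R$. Lift $T\subset M$ to a map from a projective presentation of $T$ to $p$. The cocycle condition and the pullback are then computed by $R$-linear maps from $C(X)$ to modules $V\otimes_kR$. The orders of their poles at the bad points depend only on these choices. So they extend to maps $C(X)\to V\otimes\Oo(d)$ with $d$ independent of $X$. They vanish on $E_n(X)$ for $n>d$. \eop

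If a module $T$ has no summand in the tubes over the support of $U$, every map $T\to M\otimes U$ is a sum of maps factoring through $M$, by 2.2.1 and \eqref{adj}. The $R$-module $\Hom_A(T,M)$ is finitely generated. So, for $n$ large in terms of $T$, the extensions in 5.1.1 are exact under $\Hom(T,-)$. Fix $n_0\ge m_0$ which has this property for $T_*$.

Let $X$ be exceptional and $m\ge n_0$. Let $\V\supseteq E_m(X)$ be a bundle such that the quotient $U$ is supported at good points. Its extension class defines a sequence
$$0\to X\to X_\V\to M\otimes U\to0 .$$
We call $X_\V$ a \emph{modification of $X$ above $m$}.

\st{Lemma 5.1.2} (1) \emph{$X_\V$ is exceptional, $E_m(X_\V)=\V$, and its other long blocks are those of $X$. If $\V\subseteq\V'$, then $(X_\V)_{\V'}=X_{\V'}$.}

(2) \emph{Let $F$ be small. If $m$ is large and $U$ avoids a finite set, both depending only on $F$, then $\dim F(X_\V)=\dim F(X)$.}

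(3) \emph{A map $X\to Y_\W$ extends to $X_\V\to Y_\W$ if the induced map on generic fibres takes $\V$ into $\W$.}

(4) \emph{For each $m$ there is $n(m)$ with the following property. Let $Y_\W$ be a modification above an integer at least $n(m)$. If $f:X\to Y_\W$ takes $E_m(X)$ into $E(Y)$, then some map $X\to Y$ has the same effect on $E_m(X)$.}

\pf (1) The sequence is exact under $\Hom(T_*,-)$. So the copies of $S_{ij}$ in $\kappa_j(M\otimes U)$ lift and split off. What remains is $\kappa_j(X)$ for $j\ne i$, and the prescribed extension of $U$ by $\kappa_i(X)$ for $j=i$. This also identifies the class of $X_\V\subseteq X_{\V'}$.

(2) Use \eqref{res}, and avoid the tubes on which $F$ is non-zero or which contain summands of the $T_j$.

(3) This is the naturality of the extension classes.

(4) By \eqref{adj}, the composite $X\to Y_\W\to M\otimes U$ corresponds to a map $E(X)/E_m(X)\to U$. So it is a sum of maps $X\to M\to M\otimes U$ coming from maps $C(X)\to\Oo(n)$ with $n<m$. Their images in $M\subseteq\nu P_1\otimes R$ consist of polynomials of degree less than $m$. They therefore lie in a finite-dimensional submodule $T$ depending only on $m$. By 5.1.1 the composite lifts to a map $f_1:X\to T^a\to Y_\W$.

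It remains to see that $f_1$ vanishes on $E_m(X)$. Write $f_1=gh$, where $g:T^a\to Y_\W$ is the chosen lift. The map $X\to M$ given by $\ell:C(X)\to R$ induces $\ell$ on the summand $R$ of \eqref{split}. Its other component vanishes on $E_m(X)$, since $m\ge m_0$. So it induces zero on $E_m(X)$. As $C$ commutes with direct limits and $C(T)$ is finitely generated, the kernel of $C(T)\to C(M)$ dies in $C(T')$ for some finite-dimensional $T\subseteq T'\subset M$. Choose $n(m)$ for $T'$, so that $g$ can be taken to factor through $T'^a$. Then $f-f_1$ is the required map. \eop

Suppose that $E_m(X)\cong\Oo(n)^r$ with $n\ge m\geq n_0$. For a good point $\mu$, let $\sigma_\mu X$ be the modification with $\V=E_m(X)(\mu)$. This is an additive operation on isomorphism classes.

\st{Lemma 5.1.3} \emph{There is $n_1$ such that every exceptional $X$ with $E_m(X)\cong\Oo(n)^r$ and $n>\max(m,n_1)$ has the form $\sigma_\mu X'$ with $X'$ exceptional.}

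\pf Choose a projection $C(X)\to\Oo(n)^r$ and evaluate at $\mu$. By \eqref{adj} this gives $g:X\to M_\mu^r$. We claim that $\Hom(T_*,g)$ is onto.

Otherwise a non-zero linear form $\xi$ on $\Hom(T_*,M^r_\mu)$ kills the image. Let $Q_1\to Q_0$ be a projective presentation of $T_*$. Represent $\xi$ by a map $M_\mu^r\to\nu Q_0$, and let $z:Z\to M^r_\mu$ be the pullback of $\nu Q_1\to\nu Q_0$. A map $y$ factors through $z$ exactly when $\xi\circ\Hom(T_*,y)=0$. In particular $g$ factors through $z$. The module $Z$ is a sum of copies of $M_\mu$ and a module of bounded dimension. For large $n$, the summand $\Oo(n)^r$ therefore maps into the torsion of $C(Z)$, and this torsion maps onto $k^r$.

So $Z$ has a summand $M\otimes U_1$ on which $z$ agrees, on torsion, with the map $z_1$ induced by a surjection $U_1\to k^r$. By \eqref{adj} we can write $z=z_1(1+j)$ on this summand, with $j$ zero on torsion and hence nilpotent. Every map $T_*\to M_\mu^r$ lifts along $z_1$, and so along $z$. Thus $\xi=0$, which proves the claim.

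In particular $g$ is onto. Put $X'=\ker g$. The copies of $S_{ij}$ split off as in 5.1.2(1). Hence $X'$ is exceptional, $E_m(X')=\Oo(n-1)^r$, and the extension is the one defining $\sigma_\mu X'$. \eop

\subsection{The order of the ends}

Consider exceptional modules $X$, each with a chosen integer $m(X)\ge n_0$, and write $E^X=E_{m(X)}(X)$. Let $\Gamma(X,Y)$ be the space of maps between the generic fibres of $E^X$ and $E^Y$ induced by maps $X\to Y_\W$ which take $E^X$ into $\W$. By 5.1.2(3), these maps are closed under composition, and $\Gamma(X,Y)$ is unchanged by modifying $X$ or $Y$. Direct sums are formed after modifications of large degree. So we have an additive category. Its maps are regular on the set $\Delta$ of bad points.

\st{Lemma 5.2.1} \emph{$\Gamma(X)=\Gamma(X,X)$ consists of the rational maps whose completions at $\Delta$ belong to a certain discrete order in the sense of 4.3.}

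\pf Let $\gamma$ be a rational endomorphism of $E^X$ regular on $\Delta$. Choose $\V\supseteq E^X+\gamma E^X$. A fixed projection $C(X)\to E^X$, followed by the polar part of $\gamma$, gives a map $X\to M\otimes U$. The obstruction to lifting it to $X_\V$ lies in $\Ext^1(X,X)$ and is linear in $\gamma$. If it vanishes, $\gamma$ differs from an element of $\Gamma(X)$ by a global endomorphism of $E^X$. So $\Gamma(X)$ has finite codimension in the ring of all such $\gamma$. The annihilator of the quotient is a one-sided ideal of finite codimension. Hence $\Gamma(X)$ contains all maps vanishing to high order on $\Delta$, and it defines an order.

Take a bounded set of gluings $\V$ of $E^X$. After a fixed twist, there are maps $E^X\to\V$ which agree with the given identifications to high order. The modules $X_\V$ are exceptional of bounded dimension, so they fall into finitely many isomorphism classes. An isomorphism between two of them induces an isomorphism of gluings. The same applies to $X^n$. \eop

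If some $E^X$ is non-zero, we obtain an object of rank one by making one summand very positive and raising $m(X)$. So 4.3.1 applies. Call $\alpha\in\Delta$ \emph{big} if the supremum of $p_\alpha$ over the whole category is infinite. Fix $P$ as in 4.1.2, containing an object of rank one and attaining the supremum at all other points. Every indecomposable object at those points is then a summand of $P$. By \eqref{weights}, one of the following holds.
\begin{itemize}
\item[(i)] There is no big point.
\item[(ii)] There is one big point, and the other weights are $(p)$ or $(2,2)$.
\item[(iii)] There are two big points, and all other weights are $1$.
\end{itemize}

\subsection{The number of long blocks}

\st{Theorem 5.3.1} \emph{There is an integer $m_*$ such that, for an exceptional indecomposable $X$, the pencil $\kappa_i(X)$ has at most six blocks of type $+$ of length greater than $m_*$.}

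\pf Fix $N\ge\max(n_0,n(m(P)))$ and put $m(X)=N$. Constants below do not depend on $X$. Use the chains of $\Gamma(X\oplus P)$. At each point of $\Delta$, replace the lattice of $E^X$ by a member of the chain at bounded distance. At a big point choose one whose dual is generated by its $P$-part. At the other points retain the flags given by the chains. We obtain a bundle on a weighted line satisfying \eqref{weights}.

Write this bundle as $\N\oplus\F$, where $\F$ is the sum of the indecomposable summands of slope greater than a large fixed number $m_1$. Slopes are normalized so that $\Oo(1)$ has slope $1$. There are finitely many indecomposables up to twist. So, on generic fibres,
$$E_{m_1+d}(X)\subseteq\F\subseteq E_{m_1-d}(X)$$
for a constant $d$. Choose $m_1\ge d+\max(N,n(N))$. We show that $\F$ has rank at most six.

Suppose not. Let $X'$ be the modification which replaces $\F$ by $\F(L\mu)$ at a good point $\mu$, with $L$ very large. Apply 4.3.1 to the part of $E(X')$ of degree greater than $m_1+2d$. By 5.1.2(4), some $f\in\End(X')$ acts on the generic fibre of $\F$ with two distinct eigenvalues. Let $\gamma\in\Gamma(X)$ be its effect on $E^X$. The component $\F\to\N$ of $\gamma$ is zero, and its diagonal components are regular at good points. Only the component $\gamma_1:\N\to\F$ may have poles there.

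There is a global map $\eta:\N\to\F$, respecting the flags, which has the same values as $\gamma_1$ at the big points. In case (iii), this is interpolation at two points by maps $\Oo(a)\to\Oo(b)$ with $a<b$. In case (ii) all summands are line bundles, and a line bundle of positive degree has a section not vanishing at a given ordinary point. In case (i) there is nothing to prove. So $\delta=\gamma_1-\eta$ respects the flags and is divisible by $t$ at the big points.

We can write $\delta=\sum\delta''\delta'$ with $\delta'\in\Gamma(X,P)$ and $\delta''\in\Gamma(P,X)$, where each $\delta''$ has image in the generic fibre of $\F$ and is divisible by $t$ at the big points. Such sums form a module over the semilocal ring of $\Delta$, so this can be checked on completions. At a point which is not big, the identity factors through copies of $P$. At a big point, $\delta$ is a sum of maps $tz\otimes\ell$ with $z\in\F$. Writing $\ell=\sum\ell'\delta'$ gives $tz\otimes\ell=\sum(tz\otimes\ell')\delta'$.

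Realize $\delta'$ by a map $X\to P_\W$. By 5.1.2(3), (4) and the choice of $N$, we can realize $\delta''$ by a map $P_\W\to X_\V$, where $\V$ enlarges $E^X$ only along $\F$. Subtract these composites from $f|_X$. We obtain a map from $X$ to a modification of $X$ above $m_1-d$, whose effect $\gamma-\delta$ preserves $E^X$. By 5.1.2(4), an endomorphism of $X$ has the same effect. It has two distinct eigenvalues, contrary to the indecomposability of $X$. \eop

\section{Long Jordan blocks}

A \emph{Jordan type} is a pair $\theta=(i,\lambda)$ with $\lambda$ a bad point of $M^i$. We cut along all Jordan types at once.

\subsection{Pr\"ufer modules}

For each $\theta$, extend $M^i$ to a family over the union of the good points and $\lambda$. Let $\Lambda_\theta$ be its completion at $\lambda$, a lattice over $O_\theta\cong k[[t]]$. Put
$$O=\prod O_\theta,\quad K=O[t^{-1}],\quad \Lambda=\bigoplus\Lambda_\theta,\quad \wM=\Lambda[t^{-1}],\quad q:\wM\to\Pi=\wM/\Lambda .$$
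Ranks of free $O$-modules are vectors indexed by $\theta$. Elements of $O$, and matrices of them, are called \emph{scalars}.

The module $\wM$ is a direct sum of copies of the endofinite modules $G_i$. Its endomorphisms with no invertible component form a nilpotent ideal. This ideal contains every map killing some $t^n\Lambda$.

For any module $Y$, let $V(Y)$ be the torsion of $\Lambda^*\otimes_AY$. Since $O$ is complete,
$$H(Y):=\Hom(Y,\Pi)/q\Hom(Y,\wM)=\Hom_O(V(Y),K/O).$$
Put $J(Y)=\bigcup_n\Hom(\Lambda/t^n\Lambda,Y)$. For finite-dimensional $Y$, let $W(Y)$ be $J(Y)$ modulo its divisible part, and extend $W$ by direct limits. The kernel of $J(Y)\to W(Y)$ is always divisible.

For finite-dimensional $Y$, both $W(Y)$ and the cokernel of $\Hom(\wM,Y)\to\Hom(\Lambda,Y)$ are dual to the torsion of $DY\otimes_A\Lambda$. So pushing out $0\to\Lambda\to\wM\to\Pi\to0$ identifies $W(Y)$ with the classes in $\Ext^1(\Pi,Y)$ killed by $q$.

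An \emph{isogeny} will mean a pair of natural $O$-linear maps, in opposite directions, whose composites are a fixed power of $t$. The completions of $\Cok p$ and $\Cok p^*$ become $\Lambda_\theta[t^{-1}]$ and $\Lambda_\theta^*[t^{-1}]$ when $t$ is inverted. Hence $W$, $V$ and the torsion of the sheaves $C$ at the bad points are isogenous functors.

\st{Lemma 6.1.1} \emph{There is an integer $c$ with the following properties.}

(1) \emph{$t^c$ kills $H(Y)$ and $W(Y)$ if $Y=\wM$ or $Y$ lies in a good tube.}

(2) \emph{For $v:\Lambda/t^n\Lambda\to\Pi$, the map $t^cv$ equals in $H$ a scalar multiple of the standard embedding.}

(3) \emph{For $v:\Pi\to\Pi$ there is a unique scalar $a$ with $t^c(v-a)=0$ in $H(\Pi)$.}

\pf Take two of the extended families, with local parameters $t_1,t_2$ at the added points. Let $Q$ be the tensor product over $A$ of the dual of the first with the second. If they extend the same $M^i$, let $Q'$ be the kernel of evaluation $Q\to k(x)$. Otherwise let $Q'=Q$. By \eqref{split}, $Q'$ becomes free when $t_1t_2$ is inverted. So some $(t_1t_2)^e$ acts on $Q'$ through a free module.

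We claim that the $t_1$-torsion of $Q'\otimes U$ has bounded exponent, when $t_2$ is invertible on $U$ or $U=k[t_2]/(t_2^n)$. The first case is clear. In the second, the $t_2$-torsion of $Q'$ is finitely generated in the first variable and contributes a bounded amount. Let $Q''$ be the quotient by it. Multiplication by $t_1^e$ takes the $t_1$-torsion of $Q''\otimes U$ into $Q''\otimes\ker(t_2^e|_U)$. This is finitely generated and independent of $n\ge e$. The claim follows.

Thus $V(\wM)$ and the values of $V$ on good tubes have bounded exponent. So do the kernels of the evaluations $V(\Lambda/t^n\Lambda)\to O/t^nO$ and $V(\Pi)\to K/O$. This gives (1) and (2). A map $\Pi\to\Pi$ factoring through $q$ is nilpotent, so non-zero scalars are non-zero in $H(\Pi)$. Hence the divisible part of $V(\Pi)$ is $K/O$, and $a$ in (3) is the action of $v$ on it. \eop

We also take $c$ large enough to serve for the isogenies.

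\subsection{Cuts}

A \emph{cut} of an exceptional module $X$ is an exact sequence
$$\varepsilon:\quad0\to X\to Z\xrightarrow{\ \pi\ }\Pi^r\to0$$
whose components generate $t^cW(X)$. Two cuts with the same $r$ differ by $GL_r(O)$. Since $\varepsilon$ is torsion, there is $s_n:\Pi^r\to Z$ with $\pi s_n=t^n$ for some $n$. So $q$ lifts to a map $s:\wM^r\to Z$ killing $t^n\Lambda^r$. Since $\varepsilon$ is divisible by $t^c$, the inclusion of $\ker(t^c|_{\Pi^r})$ also lifts to $Z$.

Put $U=O^r$, and let $w:U\to H(Z)$ send the basis to the components of $\pi$. Put $\Hh(Z)=w(U)+t^cH(Z)$. Let $\G$ denote the maps $\Hh(Z)\to\Hh(Z')$ induced by $A$-maps $Z'\to Z$. A \emph{morphism} $w\to w'$ is a pair $(g,h)$, with $g\in\G$ and $h$ scalar, such that $gw=w'h$.

\st{Lemma 6.2.1} \emph{There is $c_1$, independent of the cut, with the following properties.}

(1) \emph{$w$ is injective, and $H(Z)$ is the sum of a free module of rank $r$ and a module killed by $t^{c_1}$. The kernel and cokernel of $H(Z)/w(U)\to H(X)$ are killed by $t^{c_1}$.}

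(2) \emph{$\G$ contains $t^{c_1}\Hom_O(\Hh(Z),\Hh(Z'))$.}

\pf (1) Injectivity follows from $\pi s_n=t^n$. Suppose that $v\in H(Z)$ restricts to $qy$ on $X$. By 6.1.1(1), $y$ extends to $Z$. So $v$ is represented by a map factoring through $\pi$, and $t^cv\in w(U)$ by 6.1.1(3).

Let $v:X\to\Pi$ and $u\in J(X)$. By 6.1.1(2), $t^cvu=qy$, where $y:\Lambda\to\wM$ is the sum of an element of $K$ and an element of $J(\wM)$. By 6.1.1(1), $yt^c$ extends to $\wM$. Hence $t^cv$ kills $\varepsilon$ and extends to $Z$.

The elements of $t^cW(X)$ become divisible by every power of $t$ in $W(Z)$, as one sees from $s$. By the isogeny, the same holds for $t^{2c}V(X)$ in $V(Z)$. So a torsion element $v\in H(Z)$ has $t^{2c}v|_X=0$. Then $t^{3c}v\in w(U)$, and so $t^{3c}v=0$. Since $H(X)$ has finite length, (1) follows.

(2) A linear form $\ell:H(Z)\to O$ is a map $K/O\to V(Z)$. Transport it to $W(Z)$ and lift it to $J(Z)$. This gives an $A$-map $\rho:\Pi\to Z$. By naturality of the isogeny, after multiplying $\rho$ by a scalar, the scalar attached to $v\rho$ in 6.1.1(3) is $t^c\ell(v)$ for every $v$.

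The difference between $\pi\rho$ and its scalar factors through $\wM^r\oplus\ker(t^c|_{\Pi^r})$. So it lifts to $Z$, and we can correct $\rho$ to make $\pi\rho$ scalar. Then $v\rho=t^c\ell(v)$ in $H(\Pi)$ for all $v\in\Hh(Z)$. For $v':Z'\to\Pi$, the map $\rho v'$ induces $t^c\ell\otimes v'$. These maps span a submodule containing $t^{c_1}\Hom_O$ for a suitable $c_1$. \eop

The \emph{lengths of $w$} are the exponents of the elementary divisors of $U\to\Hh(Z)/\text{torsion}$. By (1), when arranged in decreasing order and padded with zeros, they differ by a bounded amount from the lengths of the Jordan blocks of $X$.

\st{Lemma 6.2.2} \emph{Let $N\ge2c$ and $\pi'=\pi+t^Nv$ with $v:Z\to\Pi^r$. Suppose that the corresponding map $w'$ is injective, and put $X'=\ker\pi'$.}

(1) \emph{$\pi'$ is a cut of the exceptional module $X'$. Its dimension is bounded in terms of $\pi$ and the lengths of $w'$.}

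(2) \emph{If $F$ is small and $N$ is large in terms of $F$, then $\dim F(X')=\dim F(X)$.}

\pf (1) By 6.1.1(3), $\pi's_n=a+qy$ with $a$ a scalar matrix invertible over $K$. Since $a+yq$ is an automorphism of $\wM^r$, the map $q$ lifts along $\pi'$. So $\pi'$ is onto. Expanding $(a+yq)^{-1}$ as a finite geometric series shows that $\ker(a+qy)$ has dimension bounded in terms of the valuation of $\det a$. As $Z=X+s_n(\Pi^r)$, this bounds $\dim X'$.

Let $\iota$ lift the inclusion of $\ker(t^c|_{\Pi^r})$ along $\pi$. By 6.1.1(2), $t^Nv\iota$ factors through $q$. So the inclusion lifts along $\pi'$ too. Hence the class $\varepsilon'$ of $\pi'$ has components in $t^cW(X')$.

Conversely let $u\in J(X')$. Then $\pi u=-t^Nvu=qy$, with $y$ as in the proof of 6.2.1(1). So $u-sy$ maps into $X$, and $yt^c$ extends to $\wM$. Therefore the class of $t^cu$ dies in $\Ext^1(\Pi,Z)$. It is then the pullback of $\varepsilon'$ along a map $\Pi\to\Pi^r$. By 6.1.1(3) and the divisibility of $\varepsilon'$, this map can be taken scalar. So the components of $\varepsilon'$ generate $t^cW(X')$.

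Suppose that $\iota:Y\to X'$ is a split monomorphism with $Y$ in a good tube. By 6.1.1(1), a retraction extends to $\rho:Z\to Y$, and $\pi\iota=qy$ for some $y$. Then $\iota-sy$ maps into $X$. The map $\rho(\iota-sy)$ is invertible, because $Y$ is not a summand of $\wM$. This contradicts the assumption that $X$ is exceptional.

(2) Let $Z_1=\{(z,y)\in Z\oplus\Pi^r\mid\pi z=t^Ny\}$. The maps $(z,y)\mapsto y$ and $(z,y)\mapsto y+vz$ have kernels $X$ and $X'$, and classes $t^N\varepsilon$ and $t^N\varepsilon'$. If $t^N$ kills the $H(T_j)$ for the modules in \eqref{res}, then $F$ is exact on both sequences. By \eqref{res} and smallness, $\dim F(\Lambda/t^n\Lambda)$ is bounded. So $F(\Pi)$ is finite-dimensional, and (2) follows. \eop

We call this operation a \emph{regluing}. It does not change $\Hh(Z)$.

\st{Lemma 6.2.3} (1) \emph{Let $X$ be indecomposable and $r$ minimal. If $(g,h)$ is an endomorphism of $w$, then $h$ has at most one eigenvalue modulo $t$.}

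(2) \emph{There is a constant $c_2$ with the following property. If two regluings of a cut admit a morphism $(g,h)$ with $h$ invertible and $g-1\in t^{c_2}\End_O\Hh(Z)$, then their kernels are isomorphic.}

\pf Let $f:Z\to Z$ induce $g$. The equation $gw=w'h$ is an equation between maps $Z\to\Pi^r$, up to a term $qy$. We remove this term by subtracting $sy$ from $f$.

In (1), the corrected map restricts to $X$. Its action on the top of $t^cW(X)$ is given by $h$ modulo $t$, and $\End(X)$ is local.

In (2), the proof of 6.2.1(2) lets us take $f=1+\rho t^{c+1}v$, with $v$ mapping to a power of $\Pi$. The map $1+t^{c+1}v\rho$ is an invertible scalar plus a map through $q$. So it is invertible, and hence so is $f$. Also $f-sy$ is invertible, since $yf^{-1}s$ is nilpotent. \eop

\subsection{The order of the ends}

Choose $N\ge2c$. The Smith form of $w$ modulo torsion gives decompositions
$$U=U_0\oplus B,\qquad \Hh(Z)=\Hh_0\oplus T,\qquad w=w^0+\phi .$$
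Here $T$ is free, $\phi:B\to T$ collects the lengths at least $N$, $w^0(U)\subseteq\Hh_0$, and $w^0(B)$ is torsion. We call $Y=(Z,w^0)$ an \emph{open object}. Its \emph{exponent} $m(Y)$ is an integer with $t^{m(Y)}\Hh_0\subseteq w^0(U_0)$. Every injective $\phi$ divisible by $t^{2c}$ gives a regluing $w^0+\phi$.

We index components of maps by $0,T,B$, with the target first. The \emph{error} of a pair $(g,h)$ is $gw-w'h$.

\st{Lemma 6.3.1} \emph{Consider pairs from $w^0+\phi$ on $Y$ to $w'^0+\phi'$ on $Y'$, where $\phi$ or $\phi'$ may be zero. A $0B$-component of the error divisible by $t^{m(Y')}$ can be removed by changing $h_{0B}$. A $T0$-component divisible by $t^{m(Y)+c_1}$ can be removed by changing $g_{T0}$. Further powers of $t$ dividing the error also divide these changes.}

\pf Divide by $w'^0|_{U'_0}$, or by $w^0|_{U_0}$ and use 6.2.1(2). No other component of the error changes. \eop

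We refer to this as \emph{absorbing} the error. For a morphism $(g,h)$, the $TB$-component of the equation is $g_{TT}\phi=\phi'h_{BB}$.

\st{Corollary 6.3.2} \emph{Let $N$ be large in terms of $m$. On modules for which $w$ has no length strictly between $m$ and $N$, replacing $\phi$ by $t^n\phi$ is a well-defined additive operation $\sigma^n$ on isomorphism classes.}

\pf Given two decompositions of $w$, apply 6.3.1 to the identity pair after multiplying both maps $\phi$ by $t^n$. The $TB$-component of its error is zero. Then use 6.2.3(2). \eop

For the rest of this section fix a Jordan type $\theta$, and decompose only the $\theta$-component of $w$. Exponents refer to this component. Scalars do not mix different types, so the equations for the other components are not affected by $\phi$.

A morphism $w^0\to w'^0$ of open objects takes $\Hh_0$ into $\Hh_0'$ and $B$ into $B'$. Let $\Gamma(Y,Y')$ be the set of its pairs of components $(g_{TT},h_{BB})$. By 6.2.1, $\Gamma(Y)$ is an order on $T,B$.

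Suppose that $\phi$ and $\phi'$ are divisible by a high power of $t$, in terms of $m(Y)$. By 6.3.1, the pairs $(g_{TT},h_{BB})$ of morphisms $w^0+\phi\to w^0+\phi'$ are exactly the morphisms of gluings $\phi\to\phi'$ in the sense of 4.2. Isomorphisms give isomorphisms, because $g$ and $h$ are triangular modulo $t$. A bounded set of gluings, multiplied by a fixed power of $t$, gives exceptional modules of bounded dimension by 6.2.2(1). Hence \emph{$\Gamma(Y)$ is discrete}, and 4.2.1 applies.

\subsection{The number of long Jordan blocks}

\st{Theorem 6.4.1} \emph{There is an integer $m_*$ such that an exceptional indecomposable has at most two Jordan blocks of type $\theta$ of length greater than $m_*$.}

\pf Fix an open object $P$ as in 4.1.2, and $N\ge m(P)+c_1+2c$. Take a minimal cut of an indecomposable $X$, and decompose it at $N$ as $w=w^0+\phi$. The resulting open object $Y$ has exponent at most $N+c_1$.

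In the chains of $\Gamma(Y\oplus P)$, choose a lattice $T'$ generated by its $P$-part and a lattice $B'$ whose dual is generated by its $P$-part. We take them at bounded distance from the given lattices. Choose bases $e_j$ and $b_j$ of their $Y$-parts with
$$\phi b_j=t^{a_j}e_j .$$
Fix constants $m_2\gg m_1\gg N$, independent of $X$. Call $j$ \emph{low} if $a_j\le m_1$, \emph{middle} if $m_1<a_j\le m_2$, and \emph{high} if $a_j>m_2$. It suffices to show that at most two indices are high.

\smallskip
\emph{Step 1: maps to and from $P$.} Recall that $\Gamma=\Gamma_T\times\Gamma_B$. By 6.3.1 and the choice of $N$, any $(\gamma',\beta')\in\Gamma(Y,P)$ and $(\gamma'',\beta'')\in\Gamma(P,Y)$ come from pairs with
\begin{equation}\label{viaP}
g'w-w_P^0h'=\gamma'\phi,\qquad g''w_P^0-wh''=-\phi\beta'' .
\end{equation}
Here $h'_{0B}b_j$ is divisible by $t^{a_j-d}$ for a constant $d$. Conversely, if a pair between $w$ and $w_P^0$ has error zero, then its $TT$- and $BB$-components belong to $\Gamma$.

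\smallskip
\emph{Step 2: integrality.} Let $(g,h)$ be an endomorphism of $w$. Write $\gamma_{jl},\beta_{jl}$ for the entries of $g_{TT},h_{BB}$ in our bases. They have poles of bounded order, and
\begin{equation}\label{entries}
\gamma_{jl}t^{a_l}=t^{a_j}\beta_{jl}.
\end{equation}
The $T0$- and $0B$-components of $gw=wh$ show that $e_j^*g_{T0}$ and $h_{0B}b_j$ are divisible by $t^{a_j-d}$, for a constant $d$.

We claim that $\gamma_{jl}$ and $\beta_{lj}$ are integral if $j$ is not low. Compose $(g,h)$ with a pair from $P$ as in \eqref{viaP}, with $\beta''=0$. By Step 1, $g_{TT}\gamma''+g_{T0}g''_{0T}$ preserves $T'$. The second term is integral in row $j$. Each $e_l$ is a sum of images of the $P$-part of $T'$ under maps $\gamma''$. So $\gamma_{jl}$ is integral. Composing instead with a pair to $P$ with $\gamma'=0$, we find that $\beta'h_{BB}+h'_{B0}h_{0B}$ preserves $B'$. This gives the assertion for $\be{}ta_{lj}$.

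By \eqref{entries}, for $l$ high, $\beta_{jl}$ is divisible by $t$ if $j$ is middle, and by a high power of $t$ if $j$ is low. Consequently
$$\chi(g,h)=(\beta_{jl}\bmod t)_{j,l\text{ high}}$$
is a homomorphism of algebras. By 6.2.3(1), each matrix in its image has a single eigenvalue.

\smallskip
\emph{Step 3: opening a gap.} Suppose that more than two indices are high. Obtain $\phi'$ from $\phi$ by adding a very large $L$ to the high exponents. Put $w'=w^0+\phi'$. Decompose $w'$ at this gap, and apply 4.2.1 and 6.3 to the resulting open object. We obtain an endomorphism $(g,h)$ of $w'$ which separates on the part above the gap. That part agrees with the span of the high $b_j$ modulo a large power of $t$. Steps 1 and 2, apart from the last sentence, also apply to $w'$. So $\chi(g,h)$ is defined and has two distinct eigenvalues.

\smallskip
\emph{Step 4: closing the gap.} As a pair from $w$ to $w$, $(g,h)$ has error $g(\phi-\phi')-(\phi-\phi')h$. Its $0B$- and $T0$-components can be absorbed. By \eqref{entries} for $w'$, its $TB$-component is a sum of terms
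$$(1-t^L)t^{a_l}\gamma_{jl}\;e_j\otimes b_l^*,\qquad -(1-t^L)t^{a_l}\beta_{lj}\;e_l\otimes b_j^*,$$
with $l$ high and $j$ not high. If $j$ is low, we cancel these terms by changing $\beta_{jl}$ and $\gamma_{lj}$ by multiples of a high power of $t$. This is allowed by 6.2.1.

If $j$ is middle, Step 2 shows that the two terms have the forms
$$\phi\circ(tb_j\otimes z^*)\quad(z^*\in B'^*),\qquad (tz\otimes e_j^*)\circ\phi\quad(z\in T').$$
We cancel them by composites through $P$.

For the second form, write $z=\sum\gamma''(y)$ with $y$ in the $P$-part of $T'$. Take $\gamma'=ty\otimes e_j^*\in t\End(T')$ and $\beta'=\beta''=0$. By \eqref{viaP}, the composite has error $g''\gamma'\phi$. The sum of the $TB$-components is the required term. The $0B$-components can be absorbed, because $\gamma'\phi=t^{a_j+1}y\otimes b_j^*$ and $a_j>m_1$.

For the first form, write $z^*=\sum y^*\beta'$. Take $\beta''=tb_j\otimes y^*$ and $\gamma'=\gamma''=0$. The composite has error $-\phi\beta''h'$. Again the $TB$-components give the required term, up to sign, and the $T0$-components can be absorbed.

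The $BB$-component of such a composite is $\beta''\beta'+h''_{B0}h'_{0B}$. Its high block is zero modulo $t$, by Step 1. So we have constructed an endomorphism of $w$ with the same value of $\chi$. This contradicts Step 2. \eop

\section{The Krull--Gabriel filtration}

\subsection{Gaps}

An exceptional module \emph{has a gap} $(m,m']$ if none of its blocks has length in this interval. A small functor is \emph{$m$-persistent} if, for every $m'$, it is non-zero on some exceptional module with a gap $(m,m']$.

\st{Proposition 7.1.1} \emph{Let $F$ be small and $m$ sufficiently large. The number of $m$-persistent factors in a finite filtration of $F$ in $\F(A)$ is bounded in terms of $F$ and $m$.}

\pf We first choose constants depending only on $F$ and $m$. For each family choose a good point $\mu$ outside the finite set in 5.1.2(2) and its dual. Choose $N_1>\max(m,n_1)$ large enough for 5.1.2(2).

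The condition that an exceptional module has no block of type $\pm$ longer than $N_1$ is the vanishing of a small functor. For type $+$, take the image of the evaluation map $\Hom(\mathsf B,\kappa X)\to C(X)|_\mu$, where $\mathsf B$ is the block with cokernel $\Oo(N_1+1)$. For type $-$ take the dual functor. Choose $N_2$ large enough for 6.3.2, and for 6.2.2(2) applied to these functors and to $F$.

Let $F_1,\dots,F_n$ be the persistent factors of a filtration. There is an exceptional module with an arbitrarily large gap on which all $F_j$ are non-zero. We change it in four steps.

(1) Reglue it so that all lengths of $w$ above the gap equal one large number $L$. By 6.2.2(2), the $F_j$ remain non-zero. The multiplicities of long blocks of types $\pm$ are dimensions of small functors. So we may also retain an arbitrarily large gap for these types.

(2) Use modifications and their duals at general points to make all blocks of types $\pm$ above the gap equally long. By 5.1.2, the $F_j$ remain non-zero and the long Jordan blocks are unchanged. Call the result $X$.

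(3) By 5.1.3 and its dual, $X$ is obtained by operations $\sigma_\mu$ and their duals from an exceptional module $X'$ whose blocks of types $\pm$ have length $N_1$ or at most $m$.

(4) The lengths of $w$ for $X'$ are at most $m+d$, or within $d$ of $L$, for a constant $d$. Dividing $\phi$ by a power of $t$, we write $X'=\sigma^aY$, where the large lengths for $Y$ lie between $N_2$ and $N_2+2d$. By the choice of $N_2$, the blocks of $Y$ of types $\pm$ have length at most $N_1$.

All blocks of $Y$ are now bounded in terms of $F$ and $m$. By Theorem 3.3.2, its indecomposable summands belong to a finite set $\mathcal Y$ depending only on $F$ and $m$. The operations leading from $Y$ to $X$ are additive on isomorphism classes and preserve $\dim F$. So $X$ is a sum of copies of modules $\widetilde Y_1,\widetilde Y_2,\dots$, indexed by distinct members $Y_l$ of $\mathcal Y$, with $\dim F(\widetilde Y_l)=\dim F(Y_l)$. Every $F_j$ is non-zero on one of them. Hence $n\le\sum_{Y'\in\mathcal Y}\dim F(Y')$. \eop

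\subsection{The main theorem}

\st{Key Theorem 7.2.1} \emph{Let $s$ be the number of families and $e$ the number of Jordan types. Then $\KG(A)\le12s+2e+3$.}

\pf Put $b=12s+2e$. By Theorem 5.3.1, its dual and Theorem 6.4.1, there is $m_*$ such that an exceptional indecomposable has at most $b$ blocks of length greater than $m_*$.

For $0\le n\le b+1$, let $\Sm_n$ consist of the small functors $F$ for which there is an $m$ with the following property: $F$ vanishes on every exceptional indecomposable having fewer than $n$ blocks of length in $(m_*,m]$. Any larger $m$ has the same property. We obtain Serre subcategories
$$\F_0\cap\Sm_{b+1}\subseteq\Sm_{b+1}\subseteq\Sm_b\subseteq\dots\subseteq\Sm_0=\Sm\subseteq\F(A).$$
It suffices to show that the objects of each successive quotient have finite length.

The functors in $\Sm_{b+1}$ vanish on all exceptional modules and on almost all good tubes. On them, $F\mapsto\sum_{i,\mu}\lim_n\dim F(M^i_\mu[n])$ is finite and additive, and vanishes only on functors of finite length. This deals with the first quotient. The function $\sum_id_{M^i}$ deals with the last.

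Let $F\in\Sm_n$, with a large integer $m$ as in the definition. Let $F'$ be a subquotient of $F$ outside $\Sm_{n+1}$. For every $m'>m$, it is non-zero on an exceptional indecomposable $X$ with at most $n$ blocks of length in $(m_*,m']$. Since $F(X)\ne0$, at least $n$ blocks of $X$ have length in $(m_*,m]$. So $X$ has a gap $(m,m']$, and $F'$ is $m$-persistent. By Proposition 7.1.1, $F$ has finite length in $\Sm_n/\Sm_{n+1}$. \eop

This proves Main theorem 1.3.1.

\end{document}
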